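\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Hbar}{\overline{\mathrm{Ham}}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\FHomeo}{\mathrm{FHomeo}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title{Infinite twists and the Hamiltonian homeomorphisms of the open ball in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in every dimension, the group of Hamiltonian homeomorphisms of the open symplectic ball, with no condition at the boundary, is not perfect, and that its finite energy elements form a proper normal subgroup. Both statements are witnessed by infinite twists. We also prove a Milnor--Wood inequality for flat symplectic ball bundles, and show that it fails for $\R^{2n}$ when $n\geq 2$. The proofs rest on a $C^0$ locality theorem for the spectral invariants of a family of Clifford tori. It yields quasimorphisms which are continuous for uniform convergence on compact sets.
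\end{abstract}

\tableofcontents

\section{Introduction}

Cristofaro-Gardiner, Humili\`ere and Seyfaddini showed that three groups of area-preserving homeomorphisms fail to be perfect: the compactly supported group of the disc \cite{CGHS1}, the group of the two-sphere, and the full group of the open disc of finite area \cite{CGHS2}. In each case the witness is an infinite twist, which cannot be approximated by diffeomorphisms of bounded Hofer norm. For volume-preserving maps in dimension at least three the picture is different. The compactly supported homeomorphisms of a ball form a simple group \cite{Fathi}, and the diffeomorphisms of an open ball form a perfect one \cite{McD80}.

It is noted in \cite{CGHS2} that infinite twists and finite energy homeomorphisms make sense on symplectic manifolds of any dimension, while the proofs there are two-dimensional. This article treats the open ball in every dimension.

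Write $p_j=\pi|z_j|^2$ on $\C^n$ and let
\[B=\{z\in\C^n: p_1+\dots+p_n<1\}.\]
We give $\Homeo(B)$ the topology of uniform convergence on compact sets. The group of {\bf Hamiltonian homeomorphisms} $\Hbar(B)$ is the closure in $\Homeo(B)$ of the group $\Ham_c(B)$ of compactly supported Hamiltonian diffeomorphisms. Its elements need not have compact support. It contains the group $\Symp_0(B)$ of all symplectomorphisms which are symplectically isotopic to the identity, as one sees by cutting off Hamiltonians. For $n=1$ it is the group of all area and orientation preserving homeomorphisms of the open disc.

\begin{question}\label{q:perfect}
Is $\Hbar(B)$ perfect when $n\geq 2$?
\end{question}

Following \cite{CGHS2}, an element of $\Hbar(B)$ has {\bf finite energy} if it is the limit of a sequence in $\Ham_c(B)$ with bounded Hofer norms. Denote the set of these elements by $\FHomeo(B)$.

\begin{question}\label{q:energy}
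Does every element of $\Hbar(B)$ have finite energy when $n\geq2$?
\end{question}

We show that the answer to both questions is no. We do not settle the harder simplicity question for the compactly supported group or for closed manifolds in dimension at least four, which is discussed in \cite{MSS}; see Remark \ref{rem:limits}.

\subsection{Non-perfectness of $\Hbar(B)$}

For a smooth function $f:[0,1)\to\R$, the {\bf twist} $\tau_f$ is the time-one map of the Hamiltonian $f(p_1+\dots+p_n)$:
\[\tau_f(z)=e^{2\pi i f'(\pi|z|^2)}z.\]
We call it an {\bf infinite twist} if $f$ is unbounded.

\begin{theo}\label{theo:main}
Let $n\geq 1$.
\begin{enumerate}
\item[(a)] No infinite twist is a product of commutators in $\Hbar(B)$. Moreover, there is a surjective homomorphism $\Hbar(B)\to\R$.
\item[(b)] $\FHomeo(B)$ is a normal subgroup of $\Hbar(B)$ which contains no infinite twist.
\end{enumerate}
\end{theo}

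The homomorphism in (a) is necessarily discontinuous, because the kernel of the Calabi homomorphism is perfect \cite{Banyaga} and dense in $\Hbar(B)$.

In dimension four, the theorem applies to all symplectic homeomorphisms, with no isotopy assumption.

\begin{corol}\label{cor:four}
For $n=2$, the closure in $\Homeo(B)$ of the group of all symplectomorphisms of $B$ is not perfect.
\end{corol}

The ball is the complement of a hyperplane $D$ in $\CP^n$, and every twist extends to a homeomorphism of $\CP^n$ which is the identity on $D$. For $n=1$ these extensions include the infinite twists of the sphere used in \cite{CGHS2}. Let $\Hbar(\CP^n,D)$ be the closure in $\Homeo(\CP^n)$ of the group of time-one maps of Hamiltonian isotopies which preserve $D$.

\begin{corol}\label{cor:cpn}
For every $n\geq1$, the group $\Hbar(\CP^n,D)$ is not perfect.
\end{corol}

\subsection{A Milnor--Wood inequality}

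Let $\Sigma_h$ be a closed oriented surface of genus $h\geq1$. A homomorphism $\pi_1(\Sigma_h)\to\Symp_0(B)$ defines a flat symplectic bundle with fibre $B$. Its {\bf Chern number} $c_1$ is the first Chern class of the vertical tangent bundle, evaluated on a section. The same definition applies to the fibre $\R^{2n}$.

\begin{theo}\label{theo:MW}
\begin{enumerate}
\item[(a)] Every flat bundle over $\Sigma_h$ with holonomy in $\Symp_0(B)$ satisfies
\[|c_1|\leq 8n(n+1)(2h-1).\]
\item[(b)] If $n\geq2$, every integer is the Chern number of a flat bundle over $\Sigma_2$ with holonomy in $\Symp(\R^{2n})$.
\end{enumerate}
\end{theo}

\subsection{Continuous quasimorphisms}

We now describe the main tool. Let $I=(\frac1{n+1},\frac1n)$. For $a\in I$, consider the Lagrangian torus
\[T_a=\{p_1=\dots=p_n=a\}\subset B.\]
It is the Clifford torus of the projective space in which a line has area $(n+1)a$. Its spectral invariant gives a homogeneous quasimorphism $\mu_a$ on Hamiltonian isotopies of $B$, with defect at most $4$. These are the quasimorphisms of Biran, Entov and Polterovich \cite{BEP}, up to the Calabi homomorphism and the choice of coefficients. As $a\to\frac1n$ the tori approach the boundary of $B$, where an infinite twist has unbounded Hamiltonian.

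No $\mu_a$ is continuous for our topology. Indeed, take a Hamiltonian equal to $\alpha+mp_1$ on a large compact set, with $\alpha\in\R$ and $m\in\Z$. Its time-one map is the identity on that set, yet $\mu_a$ takes the value $\alpha+ma$. Our main technical result, Theorem \ref{theo:locality}, says that this is the only source of discontinuity. If the time-one map is $C^0$ close to the identity along the tori, then $a\mapsto\mu_a$ is affine up to a bounded error. Nothing is assumed about the isotopy, or about the map away from the tori.

We can therefore remove the discontinuity by subtracting an affine function of $a$. Let $a_0<a_1$ be the points which cut $I$ into three equal parts, and set
\begin{equation}\label{eq:nu}
\nu_a=\mu_a-(1-t_a)\mu_{a_0}-t_a\,\mu_{a_1},\qquad t_a=\frac{a-a_0}{a_1-a_0}\in(-1,2).
\end{equation}

\begin{theo}\label{theo:nu}
For each $a\in I$, the function $\nu_a$ depends only on the time-one map, and extends to a continuous homogeneous quasimorphism $\nu_a:\Hbar(B)\to\R$ with the following properties.
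\begin{enumerate}
\item Uniform defect: the defect of $\nu_a$ is at most $16$.
\item Hofer bound: $|\nu_a(\varphi)|\leq4\|\varphi\|$ for $\varphi\in\Ham_c(B)$.
\item Twists: $\nu_a(\tau_f)=f(na)-(1-t_a)f(na_0)-t_af(na_1)$.
\end{enumerate}
\end{theo}

\subsection{Relationship with previous work}

Entov, Polterovich and Py \cite{EPP} proved that the quasimorphisms of \cite{BEP}, corrected by the Calabi homomorphism, are continuous for uniform convergence on the whole ball. Kawamoto \cite{Kawamoto} obtained continuous differences of quasimorphisms on certain closed manifolds. These results concern maps which are close to the identity everywhere. They do not apply to an approximation of an element of $\Hbar(B)$, which is uncontrolled near the boundary.

The idea of cancelling a discontinuous term by a linear combination of spectral invariants is taken from the invariants $\eta_d$ of \cite{CGHS2}. The passage from a family of quasimorphisms with controlled defects to a homomorphism follows \cite{CGHMSS}. The locality theorem uses Shelukhin's proof of Viterbo's conjecture for tori \cite{Sh2}, and Oh's separation of Floer strips into thin and thick ones \cite{Oh}. Transferring spectral bounds from a cotangent bundle to an ambient manifold is also an idea of Shelukhin \cite{Sh1,Sh2}. Such bounds control a barcode only up to a shift. What we add is control of the shift itself, in action and in degree, as the torus and the ambient manifold vary together.

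\section{Preliminaries}

\subsection{Recollections}\label{sec:recollections}

On $\C^n$ we use $\omega=d\lambda$, where $\lambda=\frac12\sum(x_jdy_j-y_jdx_j)$. On $(\C^*)^n$ put $\theta_j=\frac1{2\pi}\arg z_j\in\R/\Z$, so that $\lambda=\sum p_j\,d\theta_j$. Hamiltonian vector fields are defined by $\omega(X_H,\cdot)=-dH$.

Let $\cP$ be the group, under pointwise composition, of isotopies $g=(\varphi^t)_{t\in[0,1]}$ generated by Hamiltonians $H\in C_c^\infty([0,1]\times B)$. The map $e(g)=\varphi^1$ is a homomorphism from $\cP$ onto $\Ham_c(B)$. The {\bf Hofer norm} $\|\varphi\|$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over the Hamiltonians which generate $\varphi$. By Cartan's formula, the function
\begin{equation}\label{eq:F}
F(y)=\int_0^1\big(\lambda(X_{H_t})-H_t\big)(\varphi^t(y))\,dt
\quad\text{satisfies}\quad dF=(\varphi^1)^*\lambda-\lambda .
\end{equation}

A function $\mu$ on a group is a {\bf quasimorphism} if its {\bf defect} $\Delta=\sup|\mu(uv)-\mu(u)-\mu(v)|$ is finite. It is {\bf homogeneous} if $\mu(u^k)=k\mu(u)$ for all $k\in\Z$. A homogeneous quasimorphism is conjugation invariant, and hence
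\begin{equation}\label{eq:comm}
\big|\mu([u_1,v_1]\cdots[u_h,v_h])\big|\leq(2h-1)\Delta .
\end{equation}

All chain complexes have coefficients in $\Z/2$. A finite-dimensional graded complex $C$, filtered by action, is a direct sum of elementary complexes of two kinds. A {\bf finite bar} consists of two generators $v,w$ with $\partial w=v$, and its length is the difference of their actions. An {\bf infinite bar} consists of one generator, and starts at the action of that generator. We write $C^{(s,t]}=C^{\leq t}/C^{\leq s}$.

\begin{lemma}\label{lem:window}
Suppose that all finite bars of $C$ have length less than $\delta$, and that the natural map
\[H_j\big(C^{(t-2\delta,t]}\big)\longrightarrow H_j\big(C^{(t-\delta,t+\delta]}\big)\]
is nonzero. Then $C$ has an infinite bar of degree $j$ which starts in $(t-\delta,t]$.
\end{lemma}

\begin{proof}
The map is nonzero on some elementary summand. It must then be nonzero on the class of a generator of degree $j$ whose action lies in both windows, that is, in $(t-\delta,t]$. Suppose that the summand is a finite bar, with $\partial w=v$. If the generator is $v$, then $w$ lies in the second window and $v$ is a boundary there. If the generator is $w$, then $v$ lies in the first window and $w$ is not a cycle there. Both cases are impossible.
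\end{proof}

\subsection{Spectral invariants of the Clifford tori}\label{sec:clifford}

For $a\in I$, let $M_a$ be $\CP^n$ with the Fubini--Study form in which a line has area $(n+1)a$. The complement of a hyperplane is the ball $\{\sum p_j<(n+1)a\}$, which contains $B$. We extend elements of $\cP$ to $M_a$ by the identity. The torus $T_a\subset M_a$ is monotone with minimal Maslov number $2$, and its discs of Maslov index $2$ have area $a$. Its Floer homology over $\Z/2$ has the same rank as its ordinary homology \cite{Cho,BC}.

Let $g\in\cP$ be generated by $H$, put $\varphi=e(g)$, and suppose that $\varphi(T_a)$ is transverse to $T_a$. We recall the Floer complex $C(g,a)$ from \cite{LZ,KS}. It is generated by the chords $\gamma(t)=\varphi^t(y)$ with $y,\varphi(y)\in T_a$, each equipped with a capping $u$. Here $u$ is a disc bounded by $\gamma$ and an arc in $T_a$, and cappings of equal area are identified. The action of a generator is
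\[\int_0^1H_t(\gamma(t))\,dt-\int u^*\omega ,\]
and its degree is its Maslov index. Attaching a disc of area $a$ to $u$ lowers the action by $a$ and the degree by $2$. The differential counts holomorphic strips in $M_a$ with boundary on $\varphi(T_a)$ and $T_a$, for a generic time-dependent almost complex structure. The area of a strip is the drop in action.

The {\bf spectral invariant} $\ell_a(g)$ is the least action of a cycle representing the unit, which is a nonzero class of degree $n$. It extends by continuity to all $g\in\cP$. We use the following known properties.
\begin{enumerate}
\item[(i)] Continuity: $\ell_a$ is $1$-Lipschitz for the norm $\int_0^1\max|H_t|\,dt$, and vanishes for $H=0$.
\item[(ii)] Lagrangian control: if $H_t|_{T_a}=c$ for all $t$, then $\ell_a(g)=c$.
\item[(iii)] Triangle inequality: $\ell_a(gg')\leq\ell_a(g)+\ell_a(g')$.
\item[(iv)] Bounded spectral norm: $\ell_a(g)+\ell_a(g^{-1})\leq(n+1)a\leq2$.
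\end{enumerate}
Properties (i)--(iii) are due to Leclercq and Zapolsky \cite{LZ}. Property (iv) follows from the bound of Entov and Polterovich \cite{EP} on the spectral norm of $\CP^n$; see \cite[Section 1]{KS}. We do not mean-normalize Hamiltonians. This changes $\ell_a$ by a homomorphism, and so does not affect (iii) or (iv).

By (iii) and (iv), we have $-2\leq\ell_a(gg')-\ell_a(g)-\ell_a(g')\leq0$. Hence
\[\mu_a(g)=\lim_{k\to\infty}\frac{\ell_a(g^k)}k\]
exists and satisfies $\ell_a-2\leq\mu_a\leq\ell_a$. It is a homogeneous quasimorphism on $\cP$ with defect at most $4$. It satisfies (ii), and $|\mu_a(g)|\leq\int_0^1\max|H_t|\,dt$.

\subsection{Exact Lagrangians near the zero section}\label{sec:nearby}

Give $T^*\T^n$ the coordinates $(\theta,\xi)$ and the primitive $\lambda_0=\sum\xi_jd\theta_j$, and put $|\xi|=\max|\xi_j|$. Let $L$ be a closed connected exact Lagrangian, with a primitive of $\lambda_0|_L$ and a grading \cite{Seidel}. If $L$ is transverse to the zero section, the Floer complex $C^{\mathrm{loc}}(L)$ of $L$ with the zero section is finite-dimensional, filtered and $\Z$-graded.

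\begin{theo}[\cite{FSS,Nadler,Abouzaid,Sh2,KS}]\label{theo:viterbo}
There is a constant $C_n$ such that the following holds whenever $L\subset\{|\xi|\leq\varepsilon\}$.
\begin{enumerate}
\item There is an integer $d$ with $H_*(C^{\mathrm{loc}}(L))\cong H_{*-d}(\T^n)$.
\item The starting points of the infinite bars of $C^{\mathrm{loc}}(L)$ are within $C_n\varepsilon$ of each other.
\item Its finite bars have length at most $C_n\varepsilon$.
\end{enumerate}
\end{theo}

Item 1 holds because $L$ is isomorphic in the Fukaya category to a shift of the zero section \cite{FSS,Nadler,Abouzaid}. Item 2 is the main theorem of \cite{Sh2}, rescaled by $\varepsilon$; that theorem bounds the spectral norm for all exact Lagrangians in the unit codisc bundle. Item 3 is the bound on finite bars by the spectral norm \cite{KS}. It is stated there for Hamiltonian deformations, but the proof needs only the isomorphism just mentioned. Multiplication by action-minimizing cycles representing this isomorphism and its inverse interleaves $C^{\mathrm{loc}}(L)$ with the Floer complex of the zero section, and the sum of the two actions is the spectral norm.

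We denote by $s(L)$ the starting point of the infinite bar of top degree $d+n$. Like any spectral invariant, it extends by continuity to non-transverse $L$, and it is locally Lipschitz along smooth families of exact Lagrangians with primitives. The integer $d$ is constant along such a family if the gradings vary continuously.

\section{The quasimorphisms $\nu_a$}

In this section we prove the locality theorem and deduce Theorem \ref{theo:nu}.

\subsection{The locality theorem}

\begin{theo}\label{theo:locality}
Let $J\subset I$ be a compact interval and let $K=\bigcup_{a\in J}T_a$. There is $\kappa>0$ with the following property. If $g\in\cP$ and $\varphi=e(g)$ satisfies $|\varphi(z)-z|<\kappa$ for all $z\in K$, then there are $\alpha\in\R$ and $d\in\Z$ such that
\begin{equation}\label{eq:locality}
\Big|\ell_a(g)-\alpha+\frac d2\,a\Big|\leq2\qquad\text{for all }a\in J.
\end{equation}
Suppose in addition that $\varphi$ is the identity near $K$, and let $m\in\pi_1(\mathrm{Sp}(2n))=\Z$ be the class of the loop $t\mapsto d\varphi^t(y)$, for $y\in K$. Then we may take $d=\pm2m$, with a sign that depends only on conventions.
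\end{theo}

Here is the idea. The torus $\varphi(T_a)$ is exact in a Weinstein neighbourhood of $T_a$. Its intersection points with $T_a$ may have arbitrarily large actions and indices, but by Theorem \ref{theo:viterbo} all but $2^n$ of them cancel at very small energy. Strips which leave the neighbourhood are too large to interfere with this cancellation. So $\ell_a(g)$ is determined, up to a bounded error, by the action and degree of the surviving generators. It then remains to show that these barely depend on $a$.

\begin{proof}
{\em Step 1. Choice of constants.}

Choose $\rho>0$ so that, for all $a\in J$, the set $W_a=\{\max_j|p_j-a|\leq\rho\}$ lies in $B\cap(\C^*)^n$. The coordinates $\theta_j$ and $\xi_j=p_j-a$ identify $W_a$ with $\{|\xi|\leq\rho\}\subset T^*\T^n$. Under this identification $T_a$ is the zero section, and
\[\lambda_0=\lambda-a\sum d\theta_j .\]

Fix a compatible almost complex structure on $\{|\xi|\leq\rho\}$. The monotonicity lemma provides $\hbar>0$ with the following property, for all time-dependent almost complex structures sufficiently close to the fixed one on this set. A holomorphic strip in $M_a$ or in $T^*\T^n$, with boundary in $\{|\xi|\leq\rho/4\}$ and area less than $\hbar$, is contained in $W_a$. The constant $\hbar$ depends only on the geometry of the shell $\{\rho/2\leq|\xi|\leq\rho\}$, which the boundary does not meet. In particular it is independent of $a$ and of the boundary conditions.

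Choose $0<\delta\leq\frac14$ with $3\delta<\hbar$, and then $0<\varepsilon\leq\rho/4$ with $C_n\varepsilon<\delta$. Finally choose $\kappa$ so that moving a point of $K$ by less than $\kappa$ changes each $p_j$ by less than $\varepsilon$ and each $\theta_j$ by less than $\frac14$.

Let $g$ be as in the statement. On a neighbourhood of $K$, the difference $\theta_j\circ\varphi-\theta_j$ has a unique lift $\Theta_j$ with values in $(-\frac14,\frac14)$. Put $\Theta=\sum_j\Theta_j$.

\medskip
{\em Step 2. A family of exact graded Lagrangians.}

For $a\in J$, regard $L_a=\varphi(T_a)$ as a Lagrangian in $\{|\xi|\leq\varepsilon\}\subset T^*\T^n$, parametrized by $T_a$. We view $a$ as a coordinate on $K$, and define
\[S=F-a\,\Theta:K\to\R,\]
with $F$ as in \eqref{eq:F}. Since $\lambda_0$ vanishes on $T_a$, we have $\varphi^*\lambda_0=dF-a\,d\Theta=dS$ on $T_a$. Thus $L_a$ is exact, with primitive $S|_{T_a}$.

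To grade $L_a$, consider the forms $\Omega=dz_1\wedge\dots\wedge dz_n$ on $\C^n$ and $\Omega_0=\Omega/(z_1\cdots z_n)$ on $W_a$. Each assigns to a Lagrangian plane a squared phase in $\R/\Z$, and the $\Omega$-phase exceeds the $\Omega_0$-phase by $2\sum\theta_j$. The zero section has constant $\Omega_0$-phase, so $\Omega_0$ defines the usual notion of grading in $T^*\T^n$. For $y\in T_a$, let $V(y)\in\R$ be the net change of the $\Omega$-phase along the path $t\mapsto d\varphi^t(T_yT_a)$. Then
\[G=V-2\Theta:K\to\R\]
is a real lift of the difference between the $\Omega_0$-phases of $L_a$ and of the zero section. It therefore grades $L_a$, continuously in $a$.

It follows that the integer $d$ given by Theorem \ref{theo:viterbo} for $L_a$ is independent of $a$. We write $s(a)=s(L_a)$. Note that $d$, $s(a)$ and $\ell_a(g)$ all vary continuously under $C^\infty$-small perturbations of $g$. So in proving the estimates below we may assume any transversality that we need.

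\medskip
{\em Step 3. The generators of the two complexes.}

Fix $a\in J$ and assume that $L_a$ is transverse to $T_a$. Let $x=\varphi(y)\in L_a\cap T_a$, and let $\gamma$ be the chord from $y$ to $x$. Let $\sigma$ be the short straight path in $T_a$ from $x$ back to $y$, along which $\theta_j$ changes by $-\Theta_j(y)$. The loop formed by $\gamma$ and $\sigma$ bounds a disc in $B$, which we call the {\bf short capping} of $x$. With this capping, the action of $x$ is
\[\int_0^1H_t(\gamma(t))\,dt-\int_\gamma\lambda-\int_\sigma\lambda=-F(y)+a\,\Theta(y)=-S(y).\]
This is the action of $x$ in $C^{\mathrm{loc}}(L_a)$.

The degrees agree as well. The short capping lies in $\C^n$, so its Maslov index may be computed in the constant trivialization, from the planes $d\varphi^t(T_yT_a)$ along $\gamma$ and the tangent planes of $T_a$ along $\sigma$. Their $\Omega$-phases change by $V(y)$ and $-2\Theta(y)$ respectively. The total is $G(y)$, which is the phase difference that defines the degree $|x|$ of $x$ as a graded intersection point.

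Thus $C(g,a)$ has generators $(x,k)$, for $x\in L_a\cap T_a$ and $k\in\Z$, with
\begin{equation}\label{eq:gens}
\text{action }-S(y)-ka\qquad\text{and degree }|x|-2k .
\end{equation}

We claim that a strip $v$ contained in $W_a$ does not change $k$. Let $\beta_0\subset L_a$ and $\beta_1\subset T_a$ be its boundary paths, both from $x=\varphi(y)$ to $x'=\varphi(y')$. Transporting the short capping of $x$ along $v$ gives a capping of $x'$ which lies in $B$. Its boundary arc in $T_a$ runs back along $\beta_1$, then along $\sigma$, and then along $\varphi^{-1}\beta_0$. Projecting $v$ to $T_a$ shows that $\beta_1$ is homotopic to the projection of $\beta_0$. That projection is joined pointwise to $\varphi^{-1}\beta_0$ by a continuous family of short straight paths. So the boundary arc is homotopic in $T_a$ to the short path from $x'$ to $y'$. As $B$ is contractible, the transported capping is the short capping of $x'$. This proves the claim.

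\medskip
{\em Step 4. Locating the spectral invariant.}

Choose regular almost complex structures on $M_a$ and on $T^*\T^n$ which agree on $W_a$, and which are as close there to the fixed structure as Step 1 requires. In an action window of length less than $\hbar$, the differential of either complex counts only strips of area less than $\hbar$. These lie in $W_a$, so they are the same for the two complexes. By Step 3, any such window of $C(g,a)$ is therefore the direct sum, over $k\in\Z$, of the corresponding windows of $C^{\mathrm{loc}}(L_a)$, shifted as in \eqref{eq:gens}.

Put $\ell=\ell_a(g)$, and let $c$ be a cycle of action $\ell$ representing the unit. Its image under
\[H_n\big(C(g,a)^{(\ell-2\delta,\ell]}\big)\longrightarrow H_n\big(C(g,a)^{(\ell-\delta,\ell+\delta]}\big)\]
is nonzero, since otherwise $c$ would be homologous to a cycle of action at most $\ell-\delta$. Both windows lie in one of length $3\delta<\hbar$. So this map splits as a direct sum over $k$, and it is nonzero for some $k$.

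The finite bars of $C^{\mathrm{loc}}(L_a)$ are shorter than $\delta$, by Theorem \ref{theo:viterbo}. Lemma \ref{lem:window} now gives an infinite bar, of some degree $j$ and starting at some point $b$, with
\[j-2k=n\qquad\text{and}\qquad|b-ka-\ell|\leq\delta .\]
By Theorem \ref{theo:viterbo} again, $d\leq j\leq d+n$ and $|b-s(a)|\leq\delta$. In particular $|k-\frac d2|\leq\frac n2$. Since $na<1$, we conclude that
\begin{equation}\label{eq:step4}
\Big|\ell_a(g)-s(a)+\frac d2\,a\Big|\leq2\delta+\frac{na}2\leq1 .
\end{equation}

\medskip
{\em Step 5. The function $s$ is almost constant.}

We know that $s$ is Lipschitz, but only with a constant which depends on the derivatives of $\varphi$. We now show that the constant is at most $n/4$.

Let $Z=\{y\in K:p(\varphi(y))=p(y)\}$. Its intersection with $T_a$ parametrizes $L_a\cap T_a$. Compose $g$ with generic small flows of finitely many Hamiltonian vector fields which span the tangent spaces along $\varphi(K)$. By parametric transversality, we may then assume that $0$ is a regular value of $p\circ\varphi-p$ on $K$ and on $\partial K$. So $Z$ is a compact one-manifold.

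At a point of $Z\cap T_a$, every $p_j$ and every $p_j\circ\varphi$ equals $a$. At such a point we therefore have
\[dF=\varphi^*\lambda-\lambda=a\sum_j\big(d(\theta_j\circ\varphi)-d\theta_j\big)=a\,d\Theta .\]
Hence
\begin{equation}\label{eq:dS}
dS=-\Theta\,da\qquad\text{along }Z,
\end{equation}
and the derivatives of $\varphi$ have disappeared.

By Sard's theorem, almost every point of $J$ is a regular value of $a:Z\to J$ at which $s$ is differentiable. Near such a point, $Z$ consists of finitely many smooth branches $y_i(a)$, and $s(a)$ is always one of the actions $-S(y_i(a))$. So $s'$ is the derivative of one of these branches. By \eqref{eq:dS}, $|s'|\leq\max|\Theta|\leq n/4$ almost everywhere. As $s$ is Lipschitz and $J$ has length less than $1/n$, the function $s$ varies by less than $1$ on $J$. Together with \eqref{eq:step4}, this proves \eqref{eq:locality}, with $\alpha$ any value of $s$.

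Finally, suppose that $\varphi$ is the identity near $K$. Then $\Theta=0$ and $V=2m$, so $L_a$ is the zero section with its grading shifted by $2m$. Hence $d=\pm2m$.
\end{proof}

\subsection{Extension to homeomorphisms}

The next lemma is a version of an observation of Shtern \cite{Shtern}; see also \cite{EPP}.

\begin{lemma}\label{lem:extension}
Let $\nu$ be a homogeneous quasimorphism on $\cP$ with defect $\Delta$. Suppose that $|\nu|\leq C$ on $e^{-1}(\mathcal U)$, for some neighbourhood $\mathcal U$ of the identity in $\Homeo(B)$. Then $\nu=\bar\nu\circ e$ for a continuous homogeneous quasimorphism $\bar\nu$ on $\Hbar(B)$ with defect $\Delta$.
\end{lemma}

\begin{proof}
Let $\varphi\in\Hbar(B)$ and $N\geq1$. Since $\Homeo(B)$ is a topological group, $\varphi$ has an open neighbourhood $\mathcal V$ such that $u^{-N}v^N\in\mathcal U$ for all $u,v\in\mathcal V$. If $e(g)$ and $e(g')$ lie in $\mathcal V$, then
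\[N|\nu(g')-\nu(g)|\leq|\nu(g^{-N}g'^N)|+\Delta\leq C+\Delta .\]
As $N$ is arbitrary, $\nu(g)$ has a limit $\bar\nu(\varphi)$ when $e(g)\to\varphi$. The same estimate shows that $\bar\nu$ is continuous and that $\bar\nu\circ e=\nu$. Homogeneity and the defect bound pass to the closure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:nu}]
The absolute values of the three coefficients in \eqref{eq:nu} add up to at most $4$. So $\nu_a$ has defect at most $16$ on $\cP$, and $|\nu_a(g)|\leq4\int_0^1\max|H_t|\,dt$.

Apply Theorem \ref{theo:locality} to an interval $J$ containing $a$, $a_0$ and $a_1$. The maps which move each point of $K$ by less than $\kappa$ form a neighbourhood $\mathcal U$ of the identity. If $e(g)\in\mathcal U$, then $b\mapsto\mu_b(g)$ is within $4$ of an affine function on $J$. The combination \eqref{eq:nu} vanishes on affine functions, so $|\nu_a(g)|\leq16$. Lemma \ref{lem:extension} now gives the extension and the first property. The second follows because $\max|H_t|\leq\max H_t-\min H_t$ for a compactly supported function.

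For the third, choose smooth functions $f_k$ which equal $f$ on $[0,1-\frac1k]$ and vanish near $1$. Then $\tau_{f_k}\to\tau_f$. By Lagrangian control, $\mu_b$ takes the value $f_k(nb)$ on the flow of $f_k(\sum p_j)$. For each $b$ this equals $f(nb)$ once $k$ is large, and the formula follows by continuity.
\end{proof}

\section{Non-perfectness of $\Hbar(B)$}

\subsection{An infinite twist is not a product of commutators}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $E$ be the real vector space of all functions $I\to\R$, modulo the bounded ones. Since the defects of the $\nu_a$ are uniformly bounded, the map
\[\Phi:\Hbar(B)\to E,\qquad\Phi(\varphi)=[a\mapsto\nu_a(\varphi)],\]
is a homomorphism. Affine functions are bounded on $I$, so Theorem \ref{theo:nu} gives
\[\Phi(\tau_f)=[a\mapsto f(na)].\]
A smooth function on $[0,1)$ can be unbounded only near $1$. Hence $\Phi(\tau_f)\neq0$ for every infinite twist. As $E$ is abelian, $\tau_f$ is not a product of commutators.

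Fix one infinite twist $\tau_f$, and a linear functional on $E$ which takes the value $1$ on $\Phi(\tau_f)$. Its composition with $\Phi$ sends $\tau_{tf}$ to $t$, and so is surjective. This proves (a).

The Hofer norm is subadditive and invariant under inversion and conjugation. So products and inverses of Hofer-bounded sequences are Hofer-bounded, and so are their termwise conjugates by any sequence in $\Ham_c(B)$. Therefore $\FHomeo(B)$ is a normal subgroup of $\Hbar(B)$. If $\varphi_k\to\varphi$ and $\|\varphi_k\|\leq C$, then $|\nu_a(\varphi)|\leq4C$ for all $a$, by the Hofer bound and continuity. Thus $\FHomeo(B)\subset\ker\Phi$, which proves (b).
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:four}]
By McDuff \cite{McD91}, the space of symplectic embeddings of a closed four-ball into an open four-ball is connected. By isotopy extension, a symplectomorphism of $B$ therefore agrees on each smaller closed ball with an element of $\Ham_c(B)$. So the closure in question is $\Hbar(B)$.
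\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cpn}]
Every element of $\Hbar(\CP^n,D)$ preserves $D$, and its restriction to $B$ is a limit of elements of $\Symp_0(B)$. So restriction is a homomorphism $\Hbar(\CP^n,D)\to\Hbar(B)$. It suffices to show that its image contains an infinite twist.

Let $f_k$ be as in the proof of Theorem \ref{theo:nu}. The maps $\tau_{f_k}$ and $\tau_f$ preserve each circle $\{e^{it}z\}$, and they agree on $\{\sum p_j\leq1-\frac1k\}$. The diameter of such a circle in $\CP^n$ tends to zero as $z$ approaches $D$. Hence $\tau_f$, extended by the identity on $D$, is a homeomorphism of $\CP^n$ and is the uniform limit of the $\tau_{f_k}$.
\end{proof}

\begin{remark}
Theorem \ref{theo:locality} involves the time-one map only along the tori. So Theorem \ref{theo:main} holds, with the same proof and a smaller interval $I$, for every open set $X\subset B$ which is invariant under the standard torus action and contains $T_a$ for all $a$ close to $\frac1n$. One approximates twists by cutting off with functions of $p$. Examples are the polydisc $\{\max p_j<\frac1n\}$ and the shells $\{r<\sum p_j<1\}$.
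\end{remark}

\begin{remark}\label{rem:limits}
The homomorphism $\Phi$ detects an infinite twist through tori which leave every compact subset of $B$. By Lagrangian control, $\mu_a$ vanishes on isotopies supported away from $T_a$. The method therefore says nothing about twists which accumulate at an interior point, and it does not decide whether the compactly supported group is simple. For the same reason, the hyperplane cannot be dropped from our proof of Corollary \ref{cor:cpn}.
\end{remark}

\section{Flat symplectic bundles}

\subsection{The ball}

\begin{proof}[Proof of Theorem \ref{theo:MW}(a)]
Join the holonomies of the standard generators of $\pi_1(\Sigma_h)$ to the identity by symplectic isotopies $u_i^t,v_i^t$ of $B$. Then $\varphi^t=\prod_{i=1}^h[u_i^t,v_i^t]$ is a loop, and the bundle is obtained by clutching along it. As $TB$ is trivial, the Chern number is, up to sign, the class $m\in\pi_1(\mathrm{Sp}(2n))$ of $t\mapsto d\varphi^t(y)$.

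Let $J=[a,b]\subset I$. Cut off the Hamiltonians of $u_i^t$ and $v_i^t$ outside a sufficiently large compact set. This gives a product $g$ of $h$ commutators in $\cP$ which agrees with $\varphi^t$ near $K$ for all $t$. The last assertion of Theorem \ref{theo:locality} applies to each power $g^k$, whose loop class is $km$. It gives
\[\big|\,|\ell_b(g^k)-\ell_a(g^k)|-k|m|(b-a)\,\big|\leq4 .\]
Dividing by $k$ and using \eqref{eq:comm}, we obtain
\[|m|(b-a)=|\mu_b(g)-\mu_a(g)|\leq8(2h-1).\]
Now let $b-a$ tend to $\frac1{n(n+1)}$, the length of $I$.
\end{proof}

\subsection{Euclidean space}

Theorem \ref{theo:MW}(b) comes from the classical infinite repetition trick. The contrast between $n=1$ and $n\geq2$ which it exploits is reminiscent of the non-orderability of the standard contact spheres \cite{EKP}.

\begin{prop}\label{prop:swindle}
Let $n\geq2$, and let $H$ be any smooth function of $p_1,\dots,p_n$ on $\C^n$. Then its flow can be written as $\varphi_H^t=[U_1^t,w_1][U_2^t,w_2]$, where the $w_i$ are symplectomorphisms of $\C^n$ and the $U_i^t$ are symplectic isotopies starting at the identity.
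\end{prop}

\begin{proof}
Using a cut-off function of $p_1-p_2$, write $H=H_1+H_2$, where $H_1$ and $H_2$ are functions of $p$ supported in $\{p_2-p_1\leq1\}$ and $\{p_1-p_2\leq1\}$ respectively. Their flows commute. By symmetry, it suffices to write the flow of $H_1$ as a single commutator.

The support of $H_1$ lies in $\{x_2\leq|z_1|^2+2\}$. The time-one map of the Hamiltonian $y_2(|z_1|^2+2)$ carries this set to $\{x_2\leq0\}$. Next apply $z_2\mapsto-z_2$, and then $(x_2,y_2)\mapsto(x_2+y_2^2+1,y_2)$. This conjugates the flow of $H_1$ to a flow $\psi^t$ supported in
\[Q=\{x_2\geq1,\ |y_2|\leq x_2/2\}.\]
Let $w$ be the shear $(x_2,y_2)\mapsto(x_2,y_2+2x_2)$. The closed sets $w^k(Q)$, for $k\geq0$, are pairwise disjoint and form a locally finite family. So $U^t=\prod_{k\geq0}w^k\psi^tw^{-k}$ is a smooth symplectic isotopy, and $\psi^t=U^tw(U^t)^{-1}w^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:MW}(b)]
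Apply the proposition to $H=mp_1$, with $m\in\Z$. Its flow is a loop of class $m$ in $\pi_1(\mathrm{Sp}(2n))$. So $U_1^1,w_1,U_2^1,w_2$ define a representation of $\pi_1(\Sigma_2)$. The group $\Symp(\R^{2n})$ is connected, so we can join each $w_i$ to the identity by an isotopy $w_i^s$. The family $(s,t)\mapsto[U_i^t,w_i^s]$ is the identity for $t=0$. It therefore shows that $t\mapsto[U_i^t,w_i^t]$ is homotopic, with fixed endpoints, to $t\mapsto[U_i^t,w_i]$. The clutching loop of the flat bundle is thus homotopic to $\varphi_H^t$, and the Chern number is $\pm m$.
\end{proof}

\begin{remark}
By Proposition \ref{prop:swindle}, every radial twist of $\R^{2n}$ is a product of two commutators when $n\geq2$, however fast it grows. So the boundedness of the ball is essential in Theorem \ref{theo:main}. We do not know whether $\Symp(\R^{2n})$ is perfect for $n\geq2$; the question is recorded, for example, in \cite{Giblin}.
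\end{remark}

\end{document}
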